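# From coalescing spheres to Smoluchowski's equation, at every Knudsen number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ spheres in $\mathbb R^3$ that move by Brownian or Langevin dynamics and merge whenever they touch. Their radii and diffusivities depend on their masses. In the regime of constant mean free time, we prove that the empirical measure converges to the solution of Smoluchowski's coagulation–diffusion equation, for all times and with no smallness condition on the data. The result holds for every ratio of persistence length to radius. The limiting kernel is Smoluchowski's kernel at one extreme and the free-molecular kernel at the other. In the transition regime between them, we identify it as the growth rate of an Ornstein–Uhlenbeck sausage.

## 1. Introduction

### 1.1 The model

There are two small lengths, $\varepsilon=\varepsilon_N>0$ and $\ell=\ell_N\ge0$. A particle of mass $m\in\{1,2,\dots\}$ is a closed ball of radius $\varepsilon r_m$ in $\mathbb R^3$. Between collisions the centres move independently, according to
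$$dX=V\,dt,\qquad \theta_m\,dV=-V\,dt+\sqrt{2D_m}\,dW,\qquad \theta_m=\ell^2mD_m. \tag{1.1}$$
The equilibrium velocity law is the Maxwellian $\mathcal N(0,(m\ell^2)^{-1}I)$, the large-scale diffusivity is $D_m$, and the velocity persists over a distance of order $\ell$. When $\ell=0$, (1.1) means $dX=\sqrt{2D_m}\,dW$.

Two balls that intersect are replaced at once by a single ball with the same total mass, centre of mass and (if $\ell>0$) momentum. Several pairs may intersect at one instant, either initially or because a new ball overlaps its neighbours. They are then merged one pair at a time until no intersections remain. We identify a particle with the set of initial particles it contains, and always merge the first intersecting pair in a fixed ordering of pairs of subsets of $\{1,\dots,N\}$.

The mean free time is of order one under the scaling
$$N\varepsilon^2=\lambda:=\varepsilon+\ell\to0,\qquad \alpha_N:=\varepsilon/\lambda\to\alpha\in[0,1]. \tag{1.2}$$
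For Brownian particles this says $N\varepsilon=1$. The Knudsen number $\ell/\varepsilon$ tends to $(1-\alpha)/\alpha\in[0,\infty]$.

We assume that $D_m$ is nonincreasing, that $D_m\ge C_0^{-1}m^{-b}$ and $0<r_m\le C_0m^\chi$, and that one of the following holds:

* **(A)** $\chi=1/3$ and $b<5/6$;
* **(B)** $\ell\equiv0$, $\chi<1$ and $b<\infty$.

Case (A) includes spheres of constant density, $r_m=m^{1/3}$, with either the Stokes–Einstein law $D_m=m^{-1/3}$ or the Epstein law $D_m=m^{-2/3}$.

The $N$ initial particles are independent. Each has mass $m$ and position $x$ with density $f^0_m(x)$. Given these, its velocity is Maxwellian. We assume
$$\sum_m\|f_m^0\|_1=1,\qquad \sum_m m^k\big(\|f^0_m\|_1+\|f^0_m\|_\infty\big)<\infty\quad\text{for all }k. \tag{1.3}$$
Let $\mu^N_{m,t}$ put weight $1/N$ at the centre of each particle of mass $m$ present at time $t$.

### 1.2 Results

Fix masses $m,n$ and put $\rho=r_m+r_n$. Let $Y^\alpha$ be the difference of the positions of two independent solutions of (1.1) with these masses and with $\ell=1-\alpha$, started at the origin with Maxwellian velocities. For $\alpha\in(0,1]$ define
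$$k_L(\alpha)=\frac1{\alpha^2L}\,\mathbb E\Big|\bigcup_{0\le t\le L}B(Y^\alpha_t,\alpha\rho)\Big|,\qquad K^\alpha(m,n)=\lim_{L\to\infty}k_L(\alpha),$$
where $B(x,R)$ is a closed ball and $|\cdot|$ is volume. The limit exists by subadditivity. By Spitzer's formula for the mean volume of the Wiener sausage [12], $K^1$ is Smoluchowski's kernel. We define $K^0=k_L(0)$ to be the free-molecular kernel. Thus
$$K^1(m,n)=4\pi(D_m+D_n)(r_m+r_n),\qquad K^0(m,n)=\sqrt{8\pi}\,(r_m+r_n)^2\sqrt{\tfrac1m+\tfrac1n}.$$

Smoluchowski's equation [11] is
$$\partial_tf_m=D_m\Delta f_m+\frac12\sum_{n<m}K(n,m-n)f_nf_{m-n}-f_m\sum_{n\ge1}K(m,n)f_n. \tag{1.4}$$
A *solution* is a nonnegative family satisfying Duhamel's formula, whose gain and loss terms are integrable on $[0,T]\times\mathbb R^3$ for each $m$ and $T$.

**Theorem 1.** *Under the assumptions of §1.1, equation (1.4) with $K=K^\alpha$ and initial data $f^0$ has a unique global solution $f$. For every $T<\infty$ and every continuous $\psi$ with $|\psi(m,x)|\le Cm$,*
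$$\sup_{t\le T}\Big|\sum_m\int\psi(m,x)\,\mu^N_{m,t}(dx)-\sum_m\int\psi(m,x)f_m(t,x)\,dx\Big|\longrightarrow0\quad\text{in probability.}$$

**Theorem 2.** *The map $\alpha\mapsto K^\alpha(m,n)$ is continuous on $[0,1]$. There are absolute constants $c,C>0$ such that, for all $\alpha,m,n$,*
$$c\le K^\alpha(m,n)\Big(\frac{\alpha}{K^1(m,n)}+\frac{1-\alpha}{K^0(m,n)}\Big)\le C.$$

### 1.3 Previous work and what is new

Lang and Nguyen [7] proved the kinetic limit for Brownian spheres whose radius and diffusivity do not depend on the mass, which gives a constant kernel. Sznitman [13] treated annihilating Brownian spheres. Norris [9] presented in outline a derivation for the model with Einstein's law.

Complete derivations with mass-dependent coefficients are due to Hammond and Rezakhanlou [5], Rezakhanlou [10], and Yaghouti, Rezakhanlou and Hammond [14]; see the survey [4]. In their model, Brownian particles pass through one another and react at a finite rate, and the product is placed at the position of a randomly chosen parent. These works also treat higher dimensions and real masses, which we do not.

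For the dynamics (1.1), Li [8] found the collision probability of *two* particles when $\varepsilon\le\ell^{1+\beta}$ or $\varepsilon\ge\ell^{1-\beta}$ for some $\beta>0$. That paper records the convergence of the $N$-particle system as an open problem. In the transition regime $\ell\asymp\varepsilon$, aerosol science uses Fuchs's interpolation formula [2] and numerical first-passage computations [3].

To my knowledge, Theorem 1 is the first complete derivation of (1.4) for spheres that merge on contact and have mass-dependent radii and diffusivities. It is also the first for particles with inertia, so it gives the first derivation of (1.4) with the free-molecular and transition kernels. Case (B) reaches the whole range $\chi<1$ known for the finite-rate model in three dimensions. For $\chi>1$, convergence to a mass-conserving solution is expected to fail [14]. Uniqueness for (1.4) is taken from [6].

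### 1.4 Method

We index particles by their merger trees, an idea taken from Norris [9]. Every tree is given a *virtual* particle that ignores all particles outside the tree. Disjoint trees are then independent, and this bounds all correlations between particles of bounded mass (§4).

These bounds say nothing about large particles. To control those, we remove a few initial particles and estimate the volume swept out by all the others (§5). Together, the two estimates show that collisions in a short time window can be computed from free two-body motion (§6). The two-body problem is solved in §3. We assume (A) through §7 and treat (B) in §8.

**Conventions.** Fix $T$ and assume $\lambda\le1$. Constants may depend on $T$, on $(r,D,f^0)$, on moment exponents and on masses fixed in a statement. They do not depend on $N$ or on the sequence $(\ell_N)$. For random variables, $\|\cdot\|_p$ is the $L^p(\mathbb P)$ norm. We write $p_t(x)=(4\pi t)^{-3/2}e^{-|x|^2/4t}$. From (1.2),
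$$N\lambda\ge1,\qquad \varepsilon\le2/N\ \text{ if }\ell<\varepsilon,\qquad \varepsilon^2/\ell\le2/N\ \text{ if }\ell\ge\varepsilon.$$

## 2. Free motion

Write $\operatorname{var}(z;J)$ for the total variation of a càdlàg path on $J=[s,t]$. Since $|B(x,R)\setminus B(x',R)|\le\pi R^2|x-x'|$, approximation by finite sets of times gives the tube inequality
$$\Big|\bigcup_{u\in J}B(z_u,R)\setminus B(z_s,R)\Big|\le\pi R^2\operatorname{var}(z;J). \tag{2.1}$$
For a continuous path $z$, set
$$\Lambda(z;J)=\lambda\inf\Big\{\operatorname{var}(\hat z;J):\ \hat z\text{ càdlàg},\ \sup_J|\hat z-z|\le\varepsilon\Big\}.$$
By (2.1) and (1.2), for fixed $\rho$,
$$N\,\big|\{y:\ |y+z_u-z'_u|\le\varepsilon\rho\text{ for some }u\in J\}\big|\le C\big(\lambda^2+\Lambda(z;J)+\Lambda(z';J)\big). \tag{2.2}$$

Consider a free particle of mass $m$. Put $\theta=\theta_m$ and $Q=\ell^2V$, with $Q=0$ if $\ell=0$. Let $Z=\sqrt{2D_m}\,W$, extended by zero to negative times. Solving (1.1) gives
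$$X_t=X_0+mD_m(1-e^{-t/\theta})Q_0+\int_0^\infty e^{-u}Z_{t-\theta u}\,du,\qquad Q_t=e^{-t/\theta}Q_0+Q^\circ_t, \tag{2.3}$$
$$X_t+mD_mQ_t=X_0+mD_mQ_0+Z_t. \tag{2.4}$$
Here $Q_t^\circ=\ell\,O_{t/\ell^2}$, where $O$ is an Ornstein–Uhlenbeck process started at $0$ whose law does not depend on $\ell$.

Call an $N$-dependent random variable $\delta\ge0$ *negligible* if $\|\delta\|_p\to0$ for all $p<\infty$.

**Lemma 3.** *There are a path $\hat X$ with $|\hat X-X|\le\varepsilon$, and a nondecreasing process $A$ depending only on $W$ with $A(0)=0$, such that:*

(a) *$\lambda\operatorname{var}(\hat X;[s,t])\le\lambda mD_m|Q_0|+A(t)-A(s)$.*

(b) *$\|A(t)\|_p\le C(t+\lambda^2)$.*

(c) *For a negligible $\delta$ depending only on $W$, and all $0\le s\le t\le T$, we have $A(t)-A(s)\le C(t-s)+\delta$ and $|Q^\circ_t|\le\delta$.*

(d) *If $\ell\ge\varepsilon$, then $\hat X=X$. If $\ell<\varepsilon$, then $\mathbb EA(S)\le12D_m\mathbb ES$ for every bounded stopping time $S$ of a filtration in which $W$ is a Brownian motion.*

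*Proof.* Splitting $[0,T/\ell^2]$ into unit intervals gives $\|\sup_{t\le T}|Q_t^\circ|\|_p\le C\ell^{1-2/p}$ for $p>2$. So this supremum is negligible.

If $\ell\ge\varepsilon$, take $\hat X=X$ and $A(t)=2\int_0^t|O_{s/\ell^2}|\,ds$. Then (a) and (b) are immediate. By the ergodic theorem, $A$ converges in probability to a linear function, uniformly on $[0,T]$. By (b) the convergence holds in every $L^p$, which gives (c).

If $\ell<\varepsilon$, mark the successive times at which $Z$ has moved a distance $\varepsilon$ from its last marked position. Let $\nu(t)$ count these times in $(0,t]$, and let $\hat Z_t$ be the last marked position. Define $\hat X$ by putting $\hat Z$ in place of $Z$ in (2.3), and set
$$A(t)=2\varepsilon^2\int_0^\infty e^{-u}\nu(t-\theta u)\,du\le2\varepsilon^2\nu(t).$$
Then (a) holds because $\lambda\le2\varepsilon$. The process $\nu$ is a fixed renewal process sped up by $\varepsilon^{-2}$, with mean spacing $\varepsilon^2/6D_m$. Hence $\|\varepsilon^2\nu(t)\|_p\le C(t+\varepsilon^2)$, and $\sup_{t\le T}|\varepsilon^2\nu(t)-6D_mt|$ is negligible. This gives (b) and (c). Finally, the sum of the squared increments of $Z$ between marked times, stopped at $S$, has mean $6D_m\mathbb ES$ and is at least $\varepsilon^2\nu(S)$. This gives (d). ∎

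## 3. Two particles

Fix $m,n$, and put $\rho=r_m+r_n$ and $D=D_m+D_n$.

**Lemma 4.** *For each $L$, the function $k_L$ is continuous on $[0,1]$.*

*Proof.* Let $\alpha\to\alpha_0>0$. Using a two-sided Brownian motion $Z$, a particle with Maxwellian initial velocity can be realised as $\int_0^\infty e^{-u}(Z_{t-\theta u}-Z_{-\theta u})\,du$. In this coupling $Y^\alpha\to Y^{\alpha_0}$ uniformly on $[0,L]$, and $\sup_\alpha\sup_{t\le L}|Y_t^\alpha|$ has all moments. The set of points at a given positive distance from a compact set is Lebesgue null. So the volumes converge almost surely, and dominated convergence applies.

Now let $\alpha\to0$. The mean speed of $Y^\alpha$ is $K^0/(\pi\rho^2(1-\alpha))$, so (2.1) gives
$$k_L(\alpha)\le\frac{K^0}{1-\alpha}+\frac{4\pi\alpha\rho^3}{3L}. \tag{3.1}$$

For a lower bound, note that $Y^\alpha$ has the law of $(1-\alpha)Y^0_{\cdot/(1-\alpha)^2}$. Hence $\alpha^2Lk_L(\alpha)$ is at least $(1-\alpha)^3$ times the mean volume of the $\alpha\rho$-neighbourhood of $\Gamma=Y^0([0,L])$. The $R$-neighbourhood of a compact Lipschitz curve has volume $\pi R^2(\mathcal H^1(\Gamma)+o(1))$ as $R\to0$ [1, Theorem 3.2.39]. By Fatou's lemma,
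$$\liminf_{\alpha\to0}k_L(\alpha)\ge\pi\rho^2\,\mathbb E\mathcal H^1(\Gamma)/L.$$

It remains to see that $\mathcal H^1(\Gamma)$ is the length of the path. Fix $t<t'$. Given the velocities from time $t'$ onwards, $Y^0_{t'}-Y^0_t$ has a density, while $\{Y^0_{t'}-Y^0_s:s\ge t'\}$ is a fixed null set. So almost surely the point $Y^0_t$ is never visited after time $t$. By Fubini's theorem, $Y^0$ is injective on a set of times of full measure. The area formula finishes the proof. ∎

Start two independent free particles of masses $m,n$ from deterministic states $(x,Q_0)$ and $(x',Q_0')$, which may depend on $N$. Put
$$Y=X-X',\qquad q_t=|Q_t|+|Q'_t|,\qquad S=\inf\{t\ge0:|Y_t|\le\varepsilon\rho\},\qquad \kappa_h=\int_h^{2h}p_{Ds}\,ds.$$

**Proposition 5.** *Fix $h>0$.*

(i) *If $\lambda^2\le h$, then $N\,\mathbb P(h<S\le2h)\le C_h(1+q_0)$.*

(ii) *If $q_0\to0$ and $\liminf|x-x'|>0$, then $N\,\mathbb P(h<S\le2h)-K^\alpha(m,n)\,\kappa_h(x-x')\to0$.*

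*Proof.* Constants in this proof may depend on $h$.

*Step 1: one time interval.* Let $H(t,s)$ be the event that $|Y|\le\varepsilon\rho$ at some time in $[t,t+s]$. Equivalently, $Y_t$ lies in
$$\Sigma(t,s)=\bigcup_{t\le u\le t+s}B(Y_t-Y_u,\varepsilon\rho).$$
This set is measurable with respect to the $\sigma$-field $\mathcal G_t$ generated by $Q_t$, $Q_t'$ and the noise increments after time $t$.

A Gaussian regression in (2.3) shows that, given $\mathcal G_t$, the positions $X_t$ and $X'_t$ are independent and Gaussian. The mean and covariance of $X_t$ are
$$x+mD_m\tanh\!\big(\tfrac t{2\theta_m}\big)(Q_0+Q_t),\qquad 2D_m\Big(t-2\theta_m\tanh\!\big(\tfrac t{2\theta_m}\big)\Big)I. \tag{3.2}$$
Since $\theta_m\le C\lambda^2$, the conditional density $g_t$ of $Y_t$ is at most $Ct^{-3/2}$ for $t\ge\lambda^2$. Using also (2.2) and Lemma 3, we get for $s,t\ge\lambda^2$
$$\mathbb P(H(t,s)\mid\mathcal G_t)=\int_{\Sigma(t,s)}g_t\le Ct^{-3/2}|\Sigma(t,s)|,\qquad \big\|N|\Sigma(t,s)|\big\|_2\le C(s+\lambda\|q_t\|_2). \tag{3.3}$$
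Moreover $\|q_t\|_2\le q_0e^{-ct/\ell^2}+C\ell$. Therefore
$$N\,\mathbb P(H(t,s))\le Ct^{-3/2}(s+\lambda q_0), \tag{3.4}$$
which proves (i).

From now on assume the hypotheses of (ii), with $q_0\le1$. Then $\|q_t\|_2\le C\lambda$ for $t\ge h/4$. Fix an integer $L$, and put $\eta=L\lambda^2$ and $H_j=H(j\eta,\eta)$. The estimates below are uniform over those $j$ for which $[j\eta,(j+1)\eta]$ meets $[h,2h]$.

*Step 2: the probability of $H_j$.* Put $t=j\eta$ and $\Sigma=\Sigma(t,\eta)$. The set $\Sigma$ shrinks to the origin in probability. By (3.2), the bounded random variable $\sup_\Sigma|g_t-p_{Dt}(x-x')|$ tends to $0$ in probability.

If $\ell>0$, then $Q_t/\ell$ is Gaussian with mean $e^{-t/\theta_m}Q_0/\ell\to0$ and covariance $(1-e^{-2t/\theta_m})I/m$. So the law of the velocities at time $t$ is within $o(1)$ of the Maxwellian law in total variation. Under the Maxwellian law, rescaling space by $\lambda$ and time by $\lambda^2$ gives $N\mathbb E|\Sigma|/\eta=k_L(\alpha_N)$. Under both laws, $N|\Sigma|/\eta$ is bounded in $L^2$. By (3.3) and Lemma 4,
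$$N\,\mathbb P(H_j)/\eta=k_L(\alpha)\,p_{Dj\eta}(x-x')+o(1). \tag{3.5}$$

*Step 3: repeated contacts.* Let $E_i=H(i\lambda^2,\lambda^2)$. For $i\lambda^2\ge h/4$, (3.3) and the Cauchy–Schwarz inequality give
$$\mathbb E\big[\mathbf 1_{E_i}(1+q_{(i+1)\lambda^2}/\lambda)\big]\le C\lambda^2/N.$$
For $i'\ge i+2$, apply the Markov property at time $(i+1)\lambda^2$, then (3.4) and $N\lambda\ge1$. This yields
$$\mathbb P(E_i\cap E_{i'})\le C(i'-i)^{-3/2}\lambda^2/N.$$
The same bound is trivial for $i'=i+1$. Summing over $i<jL\le i'<(j+1)L$ gives
$$\mathbb P(H_j,\ h/2<S<j\eta)\le CL^{-1/2}\eta/N. \tag{3.6}$$

Next, $\mathbb P(S\le h/2)\to0$. Indeed, by (2.3) and the initial separation, $\limsup_N\mathbb P(S\le a)\to0$ as $a\to0$. For each $a>0$, (3.4) gives $\mathbb P(a\le S\le h/2)\to0$. The Markov property at time $h/2$ and (3.4) now give
$$\mathbb P(H_j,\ S\le h/2)\le\frac{C\eta}N\,\mathbb E\big[(1+q_{h/2}/\lambda)\mathbf 1_{S\le h/2}\big]=o(\eta/N). \tag{3.7}$$

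The law of $S$ has no atoms in $(0,\infty)$, and $\mathbb P(j\eta\le S\le(j+1)\eta)=\mathbb P(H_j)-\mathbb P(H_j,S<j\eta)$. Summing (3.5)–(3.7) over $j$, we obtain
$$\limsup_N\big|N\,\mathbb P(h<S\le2h)-k_L(\alpha)\kappa_h(x-x')\big|\le CL^{-1/2}. \tag{3.8}$$
Let $L\to\infty$. ∎

**Proof of Theorem 2.** Every $\alpha\in[0,1]$ arises from a sequence satisfying (1.2), and the constant in (3.8) does not depend on the sequence. Fix $h$ and $x\ne x'$, and compare two values of $L$ in (3.8). This shows that $k_L\to K^\alpha$ uniformly in $\alpha$, so continuity follows from Lemma 4.

For the bounds, let $n\le m$, $0<\alpha<1$ and $R=\alpha\rho$. By (3.1), $K^\alpha\le K^0/(1-\alpha)$. Next, approximate each particle by the second construction in Lemma 3, with step $R$ in place of $\varepsilon$. The two approximations have total mean variation at most $6DL/R+O(1)$ on $[0,L]$. By (2.1) with radius $3R$, we get $K^\alpha\le54\pi D\rho/\alpha\le14K^1/\alpha$. These two inequalities give the upper bound.

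For the lower bound, apply the Cauchy–Schwarz inequality to $\int_0^L\mathbf 1\{|Y_t^\alpha-y|\le R\}\,dt$, with respect to $dy\otimes\mathbb P$. This gives
$$\alpha^2k_L(\alpha)\ge\frac{\frac43\pi R^3}{2\int_0^\infty\mathbb P(|Y^\alpha_t|\le2R)\,dt}.$$
Each coordinate of the Gaussian vector $Y_t^\alpha$ has variance at least
$$2D_n\big(t-\theta_n(1-e^{-t/\theta_n})\big)\ge c\min\Big\{D_nt,\ \frac{t^2}{n(1-\alpha)^2}\Big\}.$$
So the integral is at most $C(R^2/D_n+R(1-\alpha)\sqrt n)$, with $C$ absolute. Hence $1/K^\alpha\le C(\alpha/K^1+(1-\alpha)/K^0)$. ∎

## 4. Trees and virtual particles

A *tree* is either a label $i\in\{1,\dots,N\}$ or an unordered pair $\tau=\{\tau',\tau''\}$ of trees that are *disjoint*, meaning that they share no label. We call $\tau'$ and $\tau''$ the *parents* of $\tau$. The mass $m_\tau$ is the sum of the initial masses of the labels of $\tau$.

Give each tree an independent Brownian motion $W_\tau$, and define its *virtual particle* recursively. A label is born at time $0$ in its initial state. The tree $\tau=\{\tau',\tau''\}$ is born at the time
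$$t_\tau=\inf\{t\ge t_{\tau'}\vee t_{\tau''}:\ |X_{\tau'}(t)-X_{\tau''}(t)|\le\varepsilon(r_{m_{\tau'}}+r_{m_{\tau''}})\}\in[0,\infty],$$
in the state given by the merging rule. After birth it moves freely forever, driven by $W_\tau(\cdot-t_\tau)$. Let $\mathcal F_t$ be generated by the initial data and all virtual particles up to time $t$. Given $\mathcal F_t$, the virtual particles already born continue as independent free particles.

We construct the true system by driving each particle with the noise of its merger tree. Trees that occur in it are called *real*. By induction, a real particle is born at $t_\tau$ and follows its virtual path until it merges. Its *life* is the closed interval between these two times, possibly a single point. Let $\mathcal A_t$ be the set of real trees present after all mergers at time $t$. Time $0-$ refers to the initial configuration.

We use three facts.

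* **(T1)** Virtual particles of pairwise disjoint trees are independent.
* **(T2)** Two real trees are disjoint or nested. In particular, distinct real trees of equal mass are disjoint.
* **(T3)** Let $I$ be a set of labels, and consider the first merger that joins labels in $I$ to labels outside $I$. The outside partner is a real particle, at that time, of the system built from $I^c$ alone. That system is independent of the data attached to $I$.

Fact (T3) holds because, until that merger, the particles made of labels in $I^c$ perform the same mergers in the same order in both systems.

### Integrating over initial positions

Fix a mass $m$. A tree of mass $m$ has $k\le m$ labels. There are at most $CN^k$ trees with $k$ labels, and boundedly many ways of assigning masses with sum $m$ to those labels.

Fix a tree $\tau$ and such an assignment. Let $\omega$ consist of the initial velocities of its labels and the noises of its subtrees, including $\tau$ itself. Let $y$ be the initial position of its least label, and let $\xi\in\mathbb R^{3(k-1)}$ list the other initial positions relative to $y$. By translation invariance, $t_\tau$, $Q_\tau$ and $\bar X_\tau:=X_\tau-y$ depend only on $(\omega,\xi)$.

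At a merger, $Q$ is a convex combination of the parents' values. By Lemma 3 and induction, there is a negligible $\delta_\tau$, *depending only on $\omega$*, such that for every $\xi$ and all $t_\tau\le s\le t\le T$,
$$|Q_\tau(t)|\le\delta_\tau,\qquad\Lambda(X_\tau;[s,t])\le C(t-s)+\delta_\tau. \tag{4.1}$$
We may assume $\delta_\tau\ge\lambda$. Up to relabelling there are only finitely many trees and assignments of mass $m$, so all estimates are uniform over them.

Let $\tau=\{\tau',\tau''\}$, and let $y',y''$ be the reference positions of the parents. For an interval $J\subset[0,T]$, with all variables other than $y''$ fixed, (2.2) and (4.1) give
$$\int\mathbf 1\{t_\tau\in J\}\,dy''\le\frac CN\big(|J|+\delta_{\tau'}+\delta_{\tau''}\big)\,\mathbf 1\{t_{\tau'},t_{\tau''}\le T\}. \tag{4.2}$$
Since $d\xi=d\xi'\,d\xi''\,d(y''-y')$, induction gives a negligible $\delta=\delta(\omega)$ such that
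$$\int\mathbf 1\{t_\tau\le T\}\,d\xi\le N^{1-k}(C+\delta),\qquad \int\mathbf 1\{t_\tau\in J\}\,d\xi\le N^{1-k}(C|J|+\delta)\quad\text{if }k\ge2.$$

Call $\mathsf h=(\tau,\text{assignment},\omega,\xi)$ a *history*. Define a measure on histories of mass $m$ by
$$\pi_m(F)=\frac1N\sum_{\tau,\ \text{assignments}}\mathbb E_\omega\int\mathbf 1\{t_\tau\le T\}\,F\,d\xi.$$
The preceding bounds give
$$\pi_m(1)\le C,\qquad\pi_m(\delta_\tau^p)\to0,\qquad\pi_m(k\ge2,\ t_\tau\in J)\le C|J|+o(1). \tag{4.3}$$
More generally, if $F$ does not depend on $\xi$, then $\pi_m(F)\le C\max\|F\|_2$, where the maximum is over trees and assignments.

Let $\bar f=\sum_mf_m^0$, which is a bounded probability density. Fix masses $m_1,\dots,m_j$, and let $F\ge0$ be a function of $j$ histories and $j$ reference positions. By (T1) and the boundedness of the initial densities,
$$\mathbb E\sum F\le CN^j\int F\ \prod_{i=1}^j\pi_{m_i}(d\mathsf h_i)\,\bar f(y_i)\,dy_i. \tag{4.4}$$
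The sum runs over pairwise disjoint trees of these masses that are born by time $T$, whether real or not. The integral is restricted to pairwise disjoint trees.

**Lemma 6.** *For each $m$ there is a constant $C_m$ with the following property. Fix $t\le T$, a Borel set $E\subset\mathbb R^3$, an interval $J\subset[0,T]$ and $\beta>0$. With probability tending to one, $\mu^N_{m,t}(E)\le C_m|E|+\beta$, and at most $N(C_m|J|+\beta)$ particles of mass $m$ are created by mergers during $J$.*

*Proof.* Let $U$ be either $N\mu^N_{m,t}(E)$ or the number of these mergers. By (T2), $U$ counts pairwise disjoint trees, each of which satisfies an event depending only on its own virtual particle. By (4.3) and (4.4), the probabilities of these events sum over all trees to at most $N(a+o(1))$, where $a=C_m|E|$ or $a=C_m|J|$ respectively. By (T1),
$$\mathbb E[U(U-1)\cdots(U-j+1)]\le N^j(a+o(1))^j.$$
Hence $\limsup_N\mathbb P(U>N(a+\beta))\le(a/(a+\beta))^j$ for every $j$. ∎

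## 5. The volume swept out by the whole system

This section concerns the system built from an arbitrary subset of the labels. All bounds are uniform in the subset. There are at most $2N$ real trees, and by (1.3) the total mass $\mathsf M$ satisfies $\mathbb E\mathsf M^p\le CN^p$.

**Lemma 7.** *Let $\ell>0$ and $\mathcal E(t)=\sum_{\tau\in\mathcal A_t}m_\tau|Q_\tau(t)|^8$. For every stopping time $S\le T$,*
$$\mathbb E\,\mathcal E(S-)\le CN\ell^6,\qquad\mathbb E\int_0^T\sum_{\tau\in\mathcal A_t}|Q_\tau(t)|^8\,dt\le CN\ell^8.$$

*Proof.* By convexity and conservation of momentum, $\mathcal E$ does not increase at a merger. Between mergers, the drift of $m|Q|^8$ is
$$\frac1{\ell^2D_m}\Big(-8|Q|^8+\frac{72\ell^2}m|Q|^6\Big)\le\frac{-|Q|^8+C\ell^8m^{-4}}{\ell^2D_m}\le-\frac{|Q|^8}{\ell^2D_1}+C\ell^6,$$
with $C$ independent of $m$. Also $\mathbb E\mathcal E(0-)\le CN\ell^8$. Both claims follow from Itô's formula, localisation and Fatou's lemma. ∎

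**Proposition 8.** *Fix masses $n$ and $M$. Let $z$ be a deterministic continuous path on $J=[s,t]\subset[0,T]$. Let $\mathcal S$ be the set of $y$ such that, at some time $u\in J$, the ball $B(y+z_u,\varepsilon r_n)$ meets a real particle of mass at least $M$ whose life contains $u$. Then*
$$\mathbb E|\mathcal S|\le CM^{-1/5}\big(|J|^{1/2}+\Lambda(z;J)\big)+o(1).$$
*The constant $C$ does not depend on $M$, and the $o(1)$ is uniform in $z$ and $J$.*

*Proof.* Let $\mathcal R$ be the set of real trees of mass at least $M$ whose life meets $J$, and write $J_\tau=[s_\tau,e_\tau]$ for the intersection. Let $\hat z$ be a path of finite variation within $\varepsilon$ of $z$. Let $\hat X_\tau$ and $A_\tau$ be given by Lemma 3 for the motion restarted at time $s_\tau$. Put
$$R_\tau=\varepsilon(C_0m_\tau^{1/3}+r_n+2),\qquad B_\tau(u)=B(\hat X_\tau(u)-\hat z_u,R_\tau),\qquad\Sigma_\tau=\bigcup_{u\in J_\tau}B_\tau(u).$$
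Let $\tau'$ denote the heavier parent of $\tau$, breaking ties arbitrarily. Set $\Sigma_{\tau'}=\emptyset$ if $\tau$ is a label or if $\tau'\notin\mathcal R$. Then $\mathcal S\subset\bigcup_{\mathcal R}\Sigma_\tau=\bigcup_{\mathcal R}(\Sigma_\tau\setminus\Sigma_{\tau'})$. By (2.1), $|\mathcal S|\le\mathrm I+\mathrm{II}+\mathrm{III}$, where
$$\mathrm I=\sum_{\mathcal R}|B_\tau(s_\tau)\setminus\Sigma_{\tau'}|,\qquad \mathrm{II}=\pi\sum_{\mathcal R}R_\tau^2\operatorname{var}(\hat z;J_\tau),\qquad \mathrm{III}=\pi\sum_{\mathcal R}R_\tau^2\operatorname{var}(\hat X_\tau;J_\tau).$$

For each $u$, the trees with $u\in(s_\tau,e_\tau]$ are disjoint, so their values of $m_\tau^{2/3}$ sum to at most $M^{-1/3}\mathsf M$. Integrating against $|d\hat z|$ gives
$$\mathbb E\,\mathrm{II}\le CM^{-1/3}\lambda\operatorname{var}(\hat z;J).$$
We bound the other two terms, uniformly in $\hat z$, in two cases.

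*Case $\ell\ge\varepsilon$.* Here $\hat X_\tau=X_\tau$. Using $\varepsilon^2/\ell\le2/N$, Hölder's inequality and Lemma 7,
$$\mathbb E\,\mathrm{III}\le\frac CN\,\mathbb E\int_J\sum m_\tau^{2/3}\frac{|Q_\tau|}\ell\,du\le C\Big(\frac1N\mathbb E\int_J\sum m_\tau^{16/21}\,du\Big)^{7/8}\le C|J|^{7/8}M^{-5/24}.$$
The sums are over $\tau\in\mathcal A_u$ with $m_\tau\ge M$.

Now consider $\mathrm I$. If $\Sigma_{\tau'}=\emptyset$, then $\tau$ is present at time $s-$ or has mass less than $2M$. Such trees contribute at most $C\varepsilon^3(\mathsf M+MN)$.

Otherwise $s_\tau=t_\tau$ and $B_{\tau'}(t_\tau)\subset\Sigma_{\tau'}$. By the centre-of-mass rule, the centres of $B_\tau(t_\tau)$ and $B_{\tau'}(t_\tau)$ differ by at most $C\varepsilon m_{\tau''}m_{\tau'}^{-2/3}$. The same bound holds for the difference of their radii. Hence
$$|B_\tau(t_\tau)\setminus B_{\tau'}(t_\tau)|\le C\varepsilon^3m_{\tau''}.$$
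Each time a unit of mass belongs to the lighter parent, the mass of its particle at least doubles. So $\sum m_{\tau''}\le\mathsf M\log_2\mathsf M$. Therefore $\mathbb E\,\mathrm I\le C\varepsilon^3N(M+\log N)$, which tends to $0$ because $\varepsilon\le N^{-1/2}$.

*Case $\ell<\varepsilon$.* Now $\varepsilon\le2/N$, so $\mathbb E\,\mathrm I\le C\varepsilon^3N\,\mathbb E\mathsf M\le C/N$. By Lemma 3(a),
$$\mathrm{III}\le\frac CN\sum_{\mathcal R}m_\tau^{2/3}A_\tau(|J_\tau|)+C\varepsilon^2\sum_{\mathcal R}m_\tau^{5/3}|Q_\tau(s_\tau)|.$$
Apply Lemma 3(d) conditionally at the time $s_\tau=s\vee t_\tau$. The first term then has mean at most
$$\frac CN\,\mathbb E\sum_{\mathcal R}m_\tau^{2/3}|J_\tau|\le CM^{-1/3}|J|.$$

The second term vanishes if $\ell=0$. If $\ell>0$, let $S_j$ be the minimum of $T$ and the time of the $j$th merger. By Lemma 7,
$$\mathbb E\sum_{\mathcal R}m_\tau|Q_\tau(s_\tau)|^8\le\mathbb E\mathcal E(s-)+\sum_{j<N}\mathbb E\mathcal E(S_j-)\le CN^2\ell^6\le CN^{-4}.$$
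By Hölder's inequality, the second term has mean at most
$$CN^{-2}\,(N^{-4})^{1/8}\,\big(N\,\mathbb E\mathsf M^{37/21}\big)^{7/8}\le CN^{-1/12}.$$

In both cases, taking the infimum over $\hat z$ completes the proof. ∎

**Corollary 9.** *Fix $m$. In the full system, the expected number of particles of mass $m$ that merge by time $T$ with a partner of mass at least $M$ is at most $N(CM^{-1/5}+o(1))$, with $C$ independent of $M$.*

*Proof.* Let $\tau$ be such a particle and let $I$ be its set of labels. By (T3), its reference position $y$ lies in the set $\mathcal S$ for the system built from $I^c$, with $n=m$, $z=\bar X_\tau$ and $J=[t_\tau,T]$. That system is independent of the history of $\tau$ and of $y$. Apply (4.4) to the conditional probability that $y\in\mathcal S$, and integrate over $y$ using Proposition 8. The claim follows from (4.1) and (4.3). ∎

## 6. The collision rate

Fix masses $m,n$ and a function $0\le\phi\in C_c^\infty(\mathbb R^3)$. In this section, sums run over ordered pairs $(\tau',\tau'')$ of disjoint trees of masses $(m,n)$, and $\tau=\{\tau',\tau''\}$. Set
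$$G^N_{m,n}(t)=\frac1N\sum\mathbf 1\{\tau\text{ is real},\ t_\tau\le t\}\,\phi(X_{\tau'}(t_\tau)).$$

**Proposition 10.** *There is a constant $C$ such that, for $0<h\le1$ and $0\le t\le T-2h$,*
$$\limsup_N\mathbb E\Big|G^N_{m,n}(t+2h)-G^N_{m,n}(t+h)-K^\alpha(m,n)\iint\phi(x)\kappa_h(x-x')\,\mu^N_{m,t}(dx)\,\mu^N_{n,t}(dx')\Big|\le Ch^{4/3}.$$

*Proof.* Put $J=(t+h,t+2h]$. We compare the increment of $G^N_{m,n}$ with
$$F=\frac1N\sum\mathbf 1\{\tau',\tau''\in\mathcal A_t,\ t_\tau\in J\}\,\phi(X_{\tau'}(t)).$$
This counts the pairs that would first touch during $J$ if all interactions were switched off at time $t$.

*Step 1: comparison.* There are three sources of error.

(a) *The tree $\tau$ is real and $t_\tau\in J$, but one parent is not in $\mathcal A_t$.* That parent was born by a merger in $(t,t+2h]$. In (4.4), the contact gives a factor $h/N$ by (4.2), and the birth gives a factor $h$ by (4.3). The expected contribution is at most $Ch^2+o(1)$.

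(b) *Both parents are in $\mathcal A_t$ and $t_\tau\in J$, but $\tau$ is not real.* Consider the first merger after time $t$ that involves $\tau'$ or $\tau''$. It occurs no later than $t_\tau$, and the partner is a third particle. Suppose it involves $\tau'$; the other case is symmetric.

Let $I$ be the set of labels of $\tau$. By (T3), $y'$ lies in the set $\mathcal S$ for the system built from $I^c$, with $M=1$, the path $z=\bar X_{\tau'}$ and the interval $[t,t+2h]$. This set depends on neither $y'$ nor $y''$. In (4.4), integrate first over $y''$ using (4.2), and then over $y'$ using Proposition 8 and (4.1). The expected contribution is at most
$$C\iint(h+\delta_{\tau'}+\delta_{\tau''})\big(h^{1/2}+\delta_{\tau'}+o(1)\big)\,d\pi_m\,d\pi_n\le Ch^{3/2}+o(1).$$

(c) *The pair is counted in both sums, but $\phi$ is evaluated at different points.* By (2.4), the two values differ by at most $C(\delta_{\tau'}+w)$, where $w$ is the modulus of continuity of $W_{\tau'}$ on $[0,T]$ at scale $2h$. The variable $w$ depends only on $\omega$, and $\|w\|_2\le Ch^{1/3}$. By (4.2)–(4.4), the expected contribution is at most $Ch^{4/3}+o(1)$.

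*Step 2: concentration.* The terms of $F$ are nonnegative. Given $\mathcal F_t$, two terms are independent unless they share a particle. By (4.2)–(4.4), the expected number of disjoint pairs of the relevant masses that touch by time $T$ is $O(N)$. So is the expected number of disjoint triples in which one member touches both of the others. Hence
$$\mathbb E\operatorname{Var}(F\mid\mathcal F_t)\le C/N.$$

*Step 3: the conditional mean.* Two members of $\mathcal A_t$ have not touched up to time $t$. Therefore
$$\mathbb E[F\mid\mathcal F_t]=\frac1{N^2}\sum\mathbf 1\{\tau',\tau''\in\mathcal A_t\}\,\phi(X_{\tau'}(t))\ N\,\mathbb P_{\tau',\tau''}(h<S\le2h),$$
where $\mathbb P_{\tau',\tau''}$ is the law of two free particles started from the states at time $t$.

We wish to replace the last factor by $K^\alpha(m,n)\,\kappa_h(X_{\tau'}(t)-X_{\tau''}(t))$. By Proposition 5(i), both quantities are at most $C_h(1+\delta_{\tau'}+\delta_{\tau''})$. Using (4.3), choose $\beta_N\to0$ so slowly that $(1+\delta_\tau)\mathbf 1\{\delta_\tau>\beta_N\}$ has integral $o(1)$ under $\pi_m$ and $\pi_n$. Fix $\beta>0$.

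By (4.4), pairs with $\delta_{\tau'}\vee\delta_{\tau''}>\beta_N$ contribute $o(1)$ in mean, and pairs at distance at most $\beta$ contribute at most $C_h\beta^3$. For all other pairs the replacement error tends to $0$ uniformly, because Proposition 5(ii) holds for arbitrary sequences of initial states. Let $N\to\infty$ and then $\beta\to0$. When $m=n$, the diagonal of the double integral contributes only $O(1/N)$. ∎

## 7. Proof of Theorem 1 in case (A)

We use the following result.

**Theorem** (Hammond and Rezakhanlou [6, Theorems 1.1–1.4 and Remark 1.1]). *Suppose that $D_m$ is nonincreasing and bounded below by a constant times a power of $m$, that (1.3) holds, and that the symmetric kernel $K\ge0$ satisfies*
$$\frac{K(m,n)}{(m+n)(D_m+D_n)}\to0\quad\text{as }m+n\to\infty. \tag{7.1}$$
*Then (1.4) has at most one solution on $[0,T]$. Any solution conserves $\sum_mm\|f_m(t)\|_1$ and satisfies $\sup_{t\le T}\sum_mm^2\|f_m(t)\|_1<\infty$.*

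Condition (7.1) is clear for $K^1$. For $\alpha<1$ and $n\le m$, (3.1) gives $K^\alpha(m,n)\le C_\alpha m^{2/3}n^{-1/2}$. The ratio in (7.1) is then at most $C_\alpha m^{-1/3}n^{b-1/2}$, which tends to $0$ because $b<5/6$. Write $K=K^\alpha$ from now on.

*Step 1: an approximate equation.* Fix $m$ and $0\le\phi\in C_c^\infty$. Apply Itô's formula, using (2.4), to $N^{-1}\sum\phi(X_\tau+mD_mQ_\tau)$, where the sum is over the particles of mass $m$ in $\mathcal A_t$. The martingale term has quadratic variation $O(1/N)$.

Now drop the corrections $mD_mQ_\tau$. Also replace the value of $\phi$ at each birth position by the average of its values at the parents' positions, which are within distance $C\varepsilon$. The total error is at most $CN^{-1}\sum\delta_\tau$, summed over the trees of mass $m$ born by time $T$. Its mean tends to $0$ by (4.3) and (4.4). The law of large numbers for the initial data and Corollary 9 then give
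$$\langle\mu^N_{m,t},\phi\rangle=\int f_m^0\phi+D_m\int_0^t\langle\mu^N_{m,s},\Delta\phi\rangle\,ds+\frac12\sum_{n<m}G^N_{n,m-n}(t)-\sum_{n<M}G^N_{m,n}(t)+e^N_M(t), \tag{7.2}$$
where $\limsup_N\mathbb E\sup_{t\le T}|e^N_M(t)|\le CM^{-1/5}$.

*Step 2: compactness.* Let $\phi$ range over a countable family of nonnegative functions whose span is dense in $C_c^\infty$. Each $G^N_{m,n}$ is bounded and nondecreasing. By Lemma 6 these processes are tight, and their limits are Lipschitz and vanish at time $0$. Since $M$ is arbitrary in (7.2), the processes $\langle\mu^N_{m,\cdot},\phi\rangle$ are also tight, with continuous limits.

Take any subsequence. Passing to a further subsequence and using Skorokhod's representation, we may assume that all these processes converge almost surely, uniformly on $[0,T]$. Then $\mu^N_{m,t}$ converges vaguely to a measure that is vaguely continuous in $t$. Apply Lemma 6 to rational times and open boxes with rational corners. It shows that this measure has a density $f_m(t)\le C_m$. By Fatou's lemma,
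$$\sum_mm\|f_m(t)\|_1\le\mathsf m_0:=\sum_mm\|f^0_m\|_1.$$

*Step 3: identification.* Let $G_{m,n}$ be the limit of $G^N_{m,n}$. The function $\phi(x)\kappa_h(x-x')$ is continuous and vanishes at infinity in $\mathbb R^6$. So Proposition 10 passes to the limit:
$$\mathbb E\Big|\frac{G_{m,n}(t+2h)-G_{m,n}(t+h)}h-K(m,n)\int\phi\,f_m(t)\,\Big(\frac{\kappa_h}h*f_n(t)\Big)dx\Big|\le Ch^{1/3}.$$
Integrate over $t\in[0,t_1]$, where $t_1<T$, and let $h\to0$. The kernels $\kappa_h/h$ form an approximate identity, and $f_m,f_n$ are bounded. By dominated convergence,
$$G_{m,n}(t_1)=K(m,n)\int_0^{t_1}\!\!\int\phi\,f_mf_n\,dx\,dt.$$
By continuity, this holds almost surely for all $t_1\le T$.

We have $K(m,n)\le C(m+n)$, $f_m\le C_m$ and $\sum_nn\|f_n(t)\|_1\le\mathsf m_0$. So the gain and loss terms in (1.4) are integrable. Letting $N\to\infty$ and then $M\to\infty$ in (7.2), we find that $f$ almost surely satisfies (1.4) in weak form. Uniqueness for the linear heat equation in $L^\infty_tL^1_x$ gives Duhamel's formula. Thus $f$ is a solution, and $f_m\in C([0,T];L^1)$.

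By the quoted theorem, $f$ is deterministic and does not depend on the subsequence. Since $T$ is arbitrary, this proves global existence and uniqueness. It also proves the convergence in Theorem 1 when $\psi$ has compact support in $(m,x)$.

*Step 4: general test functions.* Fix $\beta>0$. By mass conservation, the second moment bound and continuity in $L^1$, there are $M$ and a continuous compactly supported function $0\le\zeta\le1$ such that
$$\sum_{m\le M}m\int\zeta f_m(t)\,dx\ge\mathsf m_0-\beta\quad\text{for all }t\le T.$$
The total particle mass divided by $N$ is constant in time and tends to $\mathsf m_0$ in probability. So, with probability tending to one, the cutoff $\mathbf 1_{m\le M}\zeta(x)$ discards normalised particle mass at most $2\beta$, uniformly in $t\le T$. Since $|\psi|\le Cm$ and $\beta$ is arbitrary, the theorem follows. ∎

## 8. Proof of Theorem 1 in case (B)

Now $\ell=0$ and $\lambda=\varepsilon=1/N$. We may assume $1/3\le\chi<1$. The restrictions in (A) were used only in §5 and to check (7.1). Condition (7.1) holds for $K^1$ because $\chi<1$, and Lemma 7 is not needed. It remains to replace Proposition 8.

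Put $\gamma=(1-\chi)/2$ and $R_j=\varepsilon2^{j\chi}$. Define
$$\Lambda_j(z;J)=R_j\inf\Big\{\operatorname{var}(\hat z;J):\ \sup_J|\hat z-z|\le R_j\Big\},\qquad\Lambda^*=\sum_{j\ge0}2^{-j\gamma}\Lambda_j.$$

First, (4.1) holds with $\Lambda^*$ in place of $\Lambda$. To see this, let $\nu_j$ count the steps of length $R_j$ of a free particle, as in Lemma 3. Then
$$\Lambda_j(X;[s,t])\le6D_m(t-s)+\delta_j,\qquad \delta_j=2\sup_{u\le T}|R_j^2\nu_j(u)-6D_mu|.$$
Each $\delta_j$ is negligible. The norms $\|\delta_j\|_p$ are bounded uniformly in $j$ and $N$. For $R_j\le1$ this is the renewal bound used in Lemma 3. For $R_j>1$ it follows from $\mathbb P(\nu_j(T)\ge i)\le\mathbb P(\sup_{u\le T}|Z_u|\ge R_j)^i$. So $\sum_j2^{-j\gamma}\delta_j$ is negligible.

Second, in the setting of Proposition 8 we claim that
$$\mathbb E|\mathcal S|\le CM^{-\gamma}\big(|J|+\Lambda^*(z;J)\big)+o(1). \tag{8.1}$$
Say that a real tree has *level* $j$ if its mass lies in $[2^j,2^{j+1})$. A tree has at most one parent of its own level. So the real trees of level $j$ form chains, and different chains have disjoint sets of labels. There are therefore at most $2^{-j}\mathsf M$ chains of level $j$.

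Along such a chain the radius is at most $CR_j$. The centre is the sum of a continuous martingale, of diffusivity at most $D_1$, and the jumps at mergers. Absorbing a mass $m''$ causes a jump of length at most $CR_j2^{-j}m''$. The absorbed masses sum to less than $2^j$, so the jumps have total length at most $CR_j$.

Approximate the martingale during $J$ by steps of length $R_j$. As in Lemma 3(d), the conditional mean number of steps is at most $6D_1|J|/R_j^2$. Approximate $z$ to within $R_j$, and apply (2.1) with radius $CR_j$. The chain contributes at most
$$CR_j^3+CR_j\big(|J|+\Lambda_j(z;J)\big)$$
to $|\mathcal S|$ in conditional mean. Summing over the chains with $M/2<2^j\le\mathsf M$ gives
$$\mathbb E|\mathcal S|\le C\varepsilon^3\,\mathbb E\big[\mathsf M^{3\chi}\log(2+\mathsf M)\big]+C\sum_{2^j>M/2}2^{-2j\gamma}\big(|J|+\Lambda_j(z;J)\big).$$
The first term is $O(N^{3\chi-3}\log N)=o(1)$. This proves (8.1).

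With (8.1) in place of Proposition 8, Corollary 9 and (7.2) hold with $M^{-\gamma}$ in place of $M^{-1/5}$. Proposition 10 and the rest of §7 are unchanged. ∎
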